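\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wick}[1]{{:}#1{:}}
\allowdisplaybreaks

\begin{document}

\title{The Thomson--Devenish law for pair dispersion in steady Gaussian flows with a mean velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two diffusing particles carried by the same steady, incompressible Gaussian flow with a nonzero mean, in dimension three or higher. The energy spectrum is $|k|^{-1-2h}$ with $|h|<\frac12$. We prove that the mean square separation grows like $t^{2/(1-2h)}$ and that the rescaled separation converges to an explicit Richardson diffusion. When the mean flow is strong, this holds throughout the range of $h$, and at the Kolmogorov value $h=\frac13$ it is the $t^6$ law predicted by Thomson and Devenish. For $h<0$ it also holds in a fixed flow, with no small parameter, for particles released from one point. As a consequence we obtain anomalous dissipation of a passive scalar in that flow.
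\end{abstract}

\section{Introduction}

Let $d\ge3$, $h\in(-\frac12,\frac12)$ and $\kappa>0$, and consider the pair of stochastic differential equations on $\R^d=\R\times\R^{d-1}$:
\begin{equation}\label{eq:SDE}\left\{\begin{array}{l}
dX^i_t=(e_1+u(X^i_t))\,dt+\sqrt{2\kappa}\,dB^i_t,\quad i=1,2,\\
X^1_0=0,\quad X^2_0=(0,y_0).
\end{array}\right.\end{equation}
Here $u$ is a centered, stationary, isotropic and divergence-free Gaussian field which does not depend on time. Its energy spectrum is proportional to $\theta^2|k|^{-1-2h}$ on lengths between $1$ and an integral scale; see \eqref{eq:cov}. The Brownian motions $B^1,B^2$ and the field $u$ are independent.

An eddy of size $r$ has speed of order $\theta r^h$. If it acted on the pair for its whole turnover time, the mean square separation would grow like $t^{2/(1-h)}$. For $h=\frac13$ this is Richardson's $t^3$ law \cite{Ri26}. In \eqref{eq:SDE}, however, the eddies stay in place, and the mean flow carries the pair through an eddy in a time of order $r$. One then expects a relative diffusivity of order $\theta^2r^{1+2h}$, and hence
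\begin{equation}\label{eq:law}
E\big[|X^2_t-X^1_t|^2\big]\sim C(\theta^2t)^{\frac{2}{1-2h}} .
\end{equation}
For $h=\frac13$ this is the $t^6$ law which Thomson and Devenish \cite{TD05} predicted for synthetic turbulence with a strong mean velocity. The effect of such sweeping on pair dispersion has been debated on numerical and heuristic grounds (see \cite{CGHKV03,OVSH06,EB13} and the references therein). To our knowledge, \eqref{eq:law} has not been proved for any $h$.

In the present paper we prove \eqref{eq:law} together with the functional limit theorem
\begin{equation}\label{eq:main}
\Big(\frac{X^2_{Tt}-X^1_{Tt}}{\lambda}\Big)_{t\ge0}\Longrightarrow(\cZ_t)_{t\ge0},
\qquad T=\theta^{-2}\lambda^{1-2h},\quad\lambda\to\infty .
\end{equation}
The law of $\cZ$ does not depend on $\kappa$. Its transverse part is the two-point motion of a Kraichnan flow in dimension $d-1$ (see \cite{Kr68,BGK98,LR02}). If $y_0=o(\lambda)$, it leaves the origin at once and has Richardson's density
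\begin{equation}\label{eq:dens}
C\,t^{-\frac{d-1}{1-2h}}\exp\Big(-\frac{2|y|^{1-2h}}{b(1-2h)^2\,t}\Big),\quad y\in\R^{d-1},
\end{equation}
where $b$ is an explicit constant.

The closest earlier theorems concern weak coupling. Kesten and Papanicolaou \cite{KP79} treated one particle in a mixing flow with a large mean, and Komorowski and Ryzhik \cite{KR07} studied slowly decaying correlations. Komorowski, Novikov and Ryzhik \cite{KNR12} obtained a diffusion limit for the separation of two particles in weak time-dependent flows. Fannjiang \cite{Fa03} derived the Kraichnan model from flows which decorrelate in time. For steady flows without a mean the exponent is different: Armstrong, Bou-Rabee and Kuusi \cite{ABK26} obtained the growth $t^{2/(1-h)}$ when $h+1>0$ is small.

Two difficulties arise in \eqref{eq:main}. First, the time $T$ is so long that, for eddies much smaller than $\lambda$, the errors of a low-order perturbation expansion exceed the separation itself. Second, the martingale problem for $\cZ$ is not well posed at the origin, so we must show that the particles do not stick together.

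To overcome the first difficulty, we split $u$ into independent dyadic layers and replace each observable by a copy shifted downstream, into a region which the particle has not yet met. The shift is paid for by a corrector, as in the perturbed test function method \cite{PSV77}. By incompressibility the error is a smaller Wick polynomial of the same type, and the step can be repeated as often as needed. We then use the downstream distance as the time parameter and approximate the separation by a single martingale, on all scales simultaneously. This also resolves the second difficulty.

We first consider a mean flow which dominates the fluctuations by a power of $\lambda$, however small. Then every $h\in(-\frac12,\frac12)$ is allowed, and we obtain the $t^6$ law (Theorem~\ref{thm:1}).

We next consider $h<0$, where the integral scale may be infinite. In this case $\theta$ and $\kappa$ are arbitrary and fixed, and \eqref{eq:main} describes the large-time behaviour in one flow (Theorem~\ref{thm:2}). For $y_0=0$ the left-hand side of \eqref{eq:law} is twice the mean variance of a plume about its own center, the effective dispersion of hydrology \cite{Da94}. It is much smaller than the order $t^{2+2h}$ predicted by Koch and Brady \cite{KB88} for the variance of one particle averaged over flows. We do not treat $d=2$, where the transverse part of the limit degenerates, or the prediction of \cite{TD05} for flows without a mean.

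The paper is arranged as follows. Section~\ref{sec:pre} introduces the limit process and the layers. Sections~\ref{sec:strong} and \ref{sec:fixed} deal with the two cases above, and each contains its main theorem. The Appendix gives an inequality of Young type.

\subsection*{Notations}

Let $n:=d-1$, $\gamma:=1-2h$ and $\xi:=1+2h$, so that $\gamma,\xi\in(0,2)$ and $\gamma+\xi=2$. Let $\Pi:\R^d\to\R^n$ drop the first coordinate. Put
\[
\tau(r):=\theta^{-2}r^\gamma,\qquad T:=\tau(\lambda).
\]
The probability $P$, the expectation $E$ and the norms $\|\cdot\|_p$ refer to all the randomness. Constants $c,C>0$ do not depend on $\lambda$.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\lambda^{-N})$ for every $N$. We write $A\prec A'$ if, for every $\varepsilon>0$, $A\le\lambda^\varepsilon A'$ w.o.p., uniformly in the parameters involved. Polynomially many such bounds hold simultaneously. Suppose that $A'\ge\lambda^{-C}$ is nonrandom and $\|A\|_p\le C_p\lambda^C$ for all $p$. Then $A\prec A'$ is equivalent to $\|A\|_p\le C_{p,\varepsilon}\lambda^\varepsilon A'$ for all $p$ and $\varepsilon$. If $M$ is a continuous local martingale with $M_0=0$ and $\langle M\rangle_\infty\prec A'$, where $A'$ is nonrandom, the exponential inequality gives $\sup|M|\prec\sqrt{A'}$.

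\section{Preliminary}\label{sec:pre}

\subsection{The Richardson diffusion}

We identify $\R^n$ with $\{0\}\times\R^n$. For $y\in\R^n$ define the $d\times d$ matrix
\[
D(y):=4\pi\int_{\R^n}(1-\cos q\cdot y)\,|q|^{-n-\xi}\Big(I_d-\frac{q\otimes q}{|q|^2}\Big)dq ,
\]
and let $b:=e\cdot D(e)e$ for a unit vector $e\in\R^n$. We have $b>0$ because $n\ge2$. The function $D$ is homogeneous of degree $\xi$ and covariant under rotations of $\R^n$. Its transverse block is divergence-free and has trace $(n-1)D_{11}$. Hence, with $\hat y=y/|y|$,
\[
D(y)=b|y|^\xi\Big(\hat y\otimes\hat y+\frac{n-1+\xi}{n-1}(I_n-\hat y\otimes\hat y)+\frac{n+\xi}{n-1}\,e_1\otimes e_1\Big).
\]
In particular,
\begin{equation}\label{eq:rad}
\tfrac12D(y):\nabla^2|y|^p=\tfrac b2\,p\,(p+n-\gamma)\,|y|^{p-\gamma},\quad y\ne0,\ p\in\R .
\end{equation}

\begin{prop}\label{prop:Z}
Let $\cZ$ be a continuous local martingale in $\R^d$ with $\cZ_0=(0,z_0)$ and $\langle\cZ\rangle_t=\int_0^tD(\Pi\cZ_s)ds$.
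\begin{enumerate}
\item[\rm(i)] Once $\Pi\cZ$ is nonzero, it never returns to $0$.
\item[\rm(ii)] The additional condition that $\Pi\cZ_t\neq0$ for all $t>0$ determines the law of $\cZ$. Under this condition, if $z_0=0$, then $\cZ$ is self-similar with index $1/\gamma$ and $\Pi\cZ_t$ has the density \eqref{eq:dens}.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\varrho_t:=4|\Pi\cZ_t|^\gamma/(b\gamma^2)$. By \eqref{eq:rad} and It\^o's formula, while $\varrho$ is positive it is a squared Bessel process of dimension $2n/\gamma>2$. Such a process does not hit $0$ (see \cite[Chapter XI]{RY99}), which gives (i). Since $D$ is smooth and positive definite away from $0$, the martingale problem is well posed from every point with nonzero transverse part.

Let $z_0=0$ and assume the condition in (ii). Then $\varrho$ is a squared Bessel process started from $0$. After any time $\varepsilon>0$ we have the skew product representation: the direction of $\Pi\cZ$ is an independent Brownian motion on the sphere, run with the clock $c\int_\varepsilon^t\varrho_s^{-1}ds$. By scaling and the zero-one law, this clock diverges as $\varepsilon\to0$. So the direction of $\Pi\cZ_t$ is uniform and independent of $\varrho_t$. As $\varrho_t/(2t)$ has the gamma law of shape $n/\gamma$, we get \eqref{eq:dens}. The Markov property now determines the law of $\Pi\cZ$. The first coordinate is the integral of $D_{11}(\Pi\cZ)^{1/2}$ against an independent Brownian motion. Self-similarity follows from uniqueness.
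\end{proof}

We call the process in (ii) the \emph{Richardson diffusion from $z_0$}. Its existence is a by-product of Theorem~\ref{thm:1}.

\subsection{Decomposition of the flow into layers}

Fix a real radial Schwartz function $\rho$ with $\rho(0)=1$. Fix a smooth radial $\psi\ge0$, supported in $\{\frac12\le|k|\le2\}$, with $\sum_{j\in{\mathbb Z}}\psi(2^jk)^2=1$ for $k\ne0$. Put $\psi_0:=(\sum_{j\le0}\psi(2^j\cdot)^2)^{1/2}$, which is smooth, and $\psi_j:=\psi(2^j\cdot)$ for $j\ge1$. The covariance of the flow is
\begin{equation}\label{eq:cov}
E[u(x)\otimes u(0)]=\theta^2\int_{\R^d}e^{ik\cdot x}\,\rho(k)^2\sum_{j=0}^J\psi_j(k)^2\,|k|^{-d-2h}\Big(I_d-\frac{k\otimes k}{|k|^2}\Big)dk .
\end{equation}
The sum equals $1$ for $|k|\ge2^{-J}$, so $2^J$ is the integral scale. We allow $J=\infty$ when $h<0$. Almost surely $u$ is smooth and grows at most linearly, so \eqref{eq:SDE} has a unique global solution.

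Let $l_j:=2^j$ and $\alpha_j:=\theta l_j^h$ for $0\le j\le J$. The parameters $\theta,\kappa,J,y_0$ may depend on $\lambda$. In both of our cases they satisfy
\begin{equation}\label{eq:stand}
\frac{2^J}{\lambda}\to\infty,\quad \frac{y_0}{\lambda}\to z_0,\quad
\lambda^{-C}\le\kappa\le C\theta^2,\quad
\sum_{j:\,l_j\ge l}\alpha_j\le Cl^{-c}\ \ (l\ge1),
\end{equation}
and we assume this from now on. It implies that $\kappa\le C$, that $T\le\lambda^C$, and that $\tau(r)\ge cr$ for $1\le r\le2^J$.

Let $W_j$ be independent $\R^d$-valued white noises on $\R^d$, and put
\[
G_j(x):=\frac{\theta}{(2\pi)^{d/2}}\int e^{ik\cdot x}\psi_j(k)\rho(k)|k|^{-\frac d2-h-2}dk,\qquad
\Gamma_j:=(\nabla^2-I_d\Delta)G_j .
\]
We may take $u=\sum_ju_j$ with $u_j:=\Gamma_j*W_j$. By scaling, for all $m$ and $N$,
\begin{equation}\label{eq:ker}
|\nabla^mG_j(x)|\le C_{m,N}\,\alpha_j\,l_j^{2-m-\frac d2}(1+|x|/l_j)^{-N}.
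\end{equation}
Each layer has an antisymmetric stream matrix:
\begin{equation}\label{eq:stream}
u_j^q=\sum_p\partial_pK_j^{pq},\qquad K_j^{pq}:=\partial_qG_j*W_j^p-\partial_pG_j*W_j^q .
\end{equation}

\subsection{Reduction to layers of finite range}

We write $(X,B)$ for either of the two particles and its noise. The next fact is classical (see \cite{PS76,KLO12}).

\begin{prop}\label{prop:stat}
Let $F$ be a field which is jointly stationary with $u$. For each $t$, the field $(u,F)(X_t+\cdot)$ has the law of $(u,F)$ and is independent of $B$.
\end{prop}

\begin{proof}
Fix the path $B$ and let $X^x_t$ be the solution from $x$. The map $x\mapsto X_t^x$ is a bijection which preserves volume. Let $f(x)\ge0$ be a functional of $(u,F)(x+\cdot)$, and let $w$ be a probability density. By stationarity,
\[
E[f(X^0_t)]=\int E[f(X_t^0)w(x+X^0_t)]dx=E\int f(X_t^x)w(X^x_t)dx=E[f(0)].\qedhere
\]
\end{proof}

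In particular, $\|\sup_{t\le t_1}|X_t-X_0|\|_p\le C_p(1+t_1)$.

Take a smooth radial $\vartheta$ which equals $1$ near $0$ and is supported in the unit ball. For $\Lambda\ge1$ let $L_j:=\Lambda l_j$. Define $\tilde u$ by replacing $G_j$ with $G_j\vartheta(\cdot/L_j)$ and discarding the layers with $l_j>\lambda^{C_1}$, where $C_1\ge2$. This field is divergence-free, and \eqref{eq:ker} and \eqref{eq:stream} remain true.

\begin{prop}\label{prop:red}
For every $A>0$ there are $C_1$ and $\Lambda=\lambda^{o(1)}\to\infty$ with the following property. The laws of $(X^1,X^2)$ on $[0,\lambda T]$ in the flows $u$ and $\tilde u$ are at total variation distance $O(\lambda^{-A})$.
\end{prop}

\begin{proof}
By Girsanov's theorem and Proposition~\ref{prop:stat}, the relative entropy of the two laws is at most $\lambda T\|u(0)-\tilde u(0)\|_2^2/(2\kappa)$. By \eqref{eq:ker} and \eqref{eq:stand},
\[
\|u(0)-\tilde u(0)\|_2\le C_N\Lambda^{-N}+C\lambda^{-cC_1}\quad\mbox{for every }N .
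\]
Take $C_1$ large. By Pinsker's inequality, $\Lambda=\lambda^\varepsilon$ works for each $\varepsilon>0$ and all large $\lambda$. Let $\varepsilon$ tend to $0$ slowly.
\end{proof}

Since $A$ is arbitrary and all moments are polynomially bounded, it suffices to prove convergence in law, and of any given moment, for $\tilde u$. \emph{In the proofs below, $u$, $u_j$, $\Gamma_j$ and $J$ refer to the modified field.} Thus there are $O(\log\lambda)$ layers, $\Gamma_j$ is supported in the ball of radius $L_j$, and $L_j\prec l_j$. By \eqref{eq:ker}, Sobolev's inequality and a union bound,
\begin{equation}\label{eq:sup}
\sup_{|x|\le\lambda^C}|\nabla^mu_j(x)|\prec\alpha_jl_j^{-m}.
\end{equation}

We fix a power $\overline T$ of $\lambda$ with $\overline T\ge\lambda^2(T+2^J)$. All times below lie in $[0,\overline T]$, and all downstream levels $s$ lie in $[0,\overline T/4]$. We put
\[
Y_t:=X_t-te_1,\qquad\sigma(s):=\inf\{t\ge0:X_t\cdot e_1\ge s\},\qquad I[f]:=\int_If(X_t)dt ,
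\]
where $I$ is a time interval and $|I|$ is its length.

\section{Case of strong mean flows}\label{sec:strong}

In this section we impose the following conditions.

\begin{ass}\label{ass:1}
There is $c_0>0$ such that the following hold as $\lambda\to\infty$.
\begin{itemize}
\item The integral scale satisfies $2^J/\lambda\to\infty$ and $2^J\le\lambda^{1/c_0}$.
\item The fluctuations satisfy $\theta\,2^{J\max\{h,0\}}\le\lambda^{-c_0}$.
\item The diffusivity satisfies $\lambda^{-1/c_0}\le\kappa\le\theta^2$.
\item The initial separation satisfies $|y_0|\ge\lambda^{c_0}$ and $y_0/\lambda\to z_0\in\R^n$.
\end{itemize}
\end{ass}

These conditions imply \eqref{eq:stand}. For $h=\frac13$ one may take, for example, $2^J\asymp\lambda^2$, $\theta=\lambda^{-1}$, $\kappa=\lambda^{-10}$ and $|y_0|=\sqrt\lambda$.

\begin{thm}\label{thm:1}
Let $d\ge3$ and $|h|<\frac12$, and let Assumption~{\rm\ref{ass:1}} hold. Then $\lambda^{-1}(X^2_{Tt}-X^1_{Tt})$ converges in law in $C([0,\infty);\R^d)$ to the Richardson diffusion $\cZ$ from $z_0$. All moments converge for each fixed $t$. In particular, if $z_0=0$, then for $t>0$
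\[
E\big[|X^2_{Tt}-X^1_{Tt}|^2\big]\sim E\big[|\cZ_1|^2\big]\,(\theta^2Tt)^{\frac2{1-2h}},\qquad 0<E\big[|\cZ_1|^2\big]<\infty .
\]
\end{thm}

\subsection{Estimates of integrals along one trajectory}

A \emph{factor} of order $m$ and scale $l_j$ is a Gaussian field
\[
\eta(x)=\alpha_j^{-1}l_j^{|\beta|}\,\partial^\beta u_j^q(x+se_1),\qquad|\beta|\le m,\quad0\le s\le mL_j .
\]
A \emph{monomial} of order $m$ is a Wick product $f=\wick{\eta_1\cdots\eta_k}$ of factors of order $m$, with $1\le k\le m$ (see \cite[Chapter 3]{Ja97}). Let $l(f)$ be the smallest scale among its factors. By \eqref{eq:ker} and \eqref{eq:sup}, $|f|\prec1$ on balls of polynomial radius. Each $l(f)\partial_qf$ is a bounded linear combination of monomials of order $m+1$ with the same scales.

The next lemma is the main estimate. Its parameter $l_*$ equals $1$ in this section and is needed for Section~\ref{sec:fixed}.

\begin{lem}\label{lem:mono}
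Let $1\le l_*\le\lambda$ and $u^<:=\sum_{l_j<l_*}u_j$. Assume the following.
\begin{enumerate}
\item[\rm(a)] $\kappa/l_*+\sum_{l_j\ge l_*}\alpha_j\le\lambda^{-c}$ for some $c>0$ and all large $\lambda$.
\item[\rm(b)] W.o.p., $|Y_t-Y_{t'}|\le\frac12\max\{l_*,|t-t'|\}$ for all $t,t'$.
\item[\rm(c)] $|I[u^<\cdot\nabla f]|\prec l_*\,l(f)^{-1}\sqrt{|I|}$ for the monomials $f$ of each order.
\end{enumerate}
Let $f$ be a monomial of a given order with $l:=l(f)\ge l_*$, and put $g:=f(\cdot+4\Lambda le_1)$. Then, simultaneously for all $I$,
\begin{align}
|I[f]|&\prec l_*\sqrt{l|I|},\label{eq:m1}\\
|I[f]-I[g]|&\prec l+l_*\sqrt{|I|}\,\Big(1+\sum_i\alpha_i\sqrt{\min\{l_i,l\}}\Big).\label{eq:m2}
\end{align}
\end{lem}

\begin{proof}
Both bounds are clear for $|I|\le1$. By rounding the endpoints to integers, it suffices to treat one nonrandom interval with $|I|\ge1$. Let $f$ have order $m$, and write $l=l_j$ and $L=L_j$.

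We first prove that
\begin{equation}\label{eq:fresh}
|I[g]|\prec\sqrt{l|I|}.
\end{equation}
This is clear if $|I|\le L$. For $k\ge0$, let $I_k$ be the set of $t\in[\sigma(kL),\sigma((k+1)L))$ such that
\[
t\le\sigma(kL)+2L,\qquad X_t\cdot e_1\ge(k-1)L,\qquad|X_t|\le\lambda\overline T .
\]
Put $\Xi_k:=\int_{I_k}g(X_t)dt$, so that $|\Xi_k|\prec L$. Let ${\mathcal G}_s$ be generated by $B$, the noises $W_i$ with $i\ne j$, and $W_j$ on $\{x_1\le s\}$.

The path up to $\sigma((k+1)L)$ is ${\mathcal G}_{(k+2)L}$-measurable. Since the layers are independent, $g$ is the Wick product of its factors from layer $j$, multiplied by a function of the other layers. For $t\in I_k$, these factors of $g(X_t)$ involve $W_j$ only on the slab $(k+2)L\le x_1\le(k+m+6)L$. A nonempty Wick product has mean zero. Hence $E[\Xi_k\mid{\mathcal G}_{(k+2)L}]=0$, and $\Xi_k$ is ${\mathcal G}_{(k+m+6)L}$-measurable.

Thus the $\Xi_k$ with $k$ in one residue class modulo $m+4$ are martingale differences. Burkholder's inequality gives $|\sum_{k_1\le k<k_2}\Xi_k|\prec L\sqrt{k_2-k_1}$, simultaneously in $k_1,k_2$. By (b), w.o.p.\ the three restrictions defining $I_k$ remove nothing. Moreover, $I$ consists of at most $2|I|/L$ consecutive intervals $I_k$ and two pieces of length at most $2L$. This proves \eqref{eq:fresh}.

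We next compare $f$ with $g$. Let $f_s:=f(\cdot+se_1)$ and $\chi:=\int_0^{4L}f_sds$, so that $\partial_1\chi=g-f$. For $I=[t,t']$, It\^o's formula gives
\begin{equation}\label{eq:ito}
I[f]-I[g]=\chi(X_t)-\chi(X_{t'})+\sqrt{2\kappa}\int_I\nabla\chi(X)\cdot dB+\kappa I[\Delta\chi]+I[u\cdot\nabla\chi].
\end{equation}
Here $|\chi|\prec l$ and $|\nabla\chi|\prec1$. By (c) and Minkowski's inequality, $|I[u^<\cdot\nabla\chi]|\prec l_*\sqrt{|I|}$.

For the remaining terms, fix $p\ge2$ and define
\[
{\mathcal N}_m:=\sup\Big\{\frac{\|I[f']\|_p}{\sqrt{l(f')|I|}}:\ f'\mbox{ a monomial of order }m,\ l(f')\ge l_*\Big\}.
\]
By Proposition~\ref{prop:stat}, ${\mathcal N}_m\le C_m\overline T^{1/2}$. The field $l^2\Delta f_s$ is a bounded combination of monomials of order $m+4$ and smallest scale $l$.

Let $l_i\ge l_*$ and write $f_s=\wick{\eta_1\cdots\eta_k}$. Since $\dv u_i=0$, the product formula for Wick products yields
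\begin{equation}\label{eq:wick}
u_i\cdot\nabla f_s=\dv(u_if_s)=\wick{u_i\cdot\nabla f_s}+\sum_{a=1}^kE[u_i(0)\eta_a(0)]\cdot\nabla\,\wick{\prod_{a'\ne a}\eta_{a'}}.
\end{equation}
The first term on the right is $\alpha_i/l$ times a bounded combination of monomials of smallest scale $\min\{l_i,l\}$. A term of the sum vanishes if $k=1$, because it is the gradient of a constant. It also vanishes unless $\eta_a$ belongs to layer $i$, which forces $l_i\ge l$. Otherwise it is $\alpha_i/l'$ times a bounded combination of monomials of smallest scale $l'$, for some $l'\ge l$. All these monomials have order $m+4$.

We integrate over $s\in[0,4L]$ and use $L/\sqrt{l'}\le\Lambda\sqrt l$. Then \eqref{eq:ito} gives, for every $\varepsilon>0$,
\begin{equation}\label{eq:rec}
\begin{split}
\|I[f]-I[g]\|_p\le{}&C\lambda^\varepsilon\big(l+l_*\sqrt{|I|}\big)\\
&+C\Lambda\,{\mathcal N}_{m+4}\sqrt{|I|}\,\Big(\frac{\kappa}{\sqrt l}+\sum_{l_i\ge l_*}\alpha_i\sqrt{\min\{l_i,l\}}\Big).
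\end{split}
\end{equation}
If $|I|\le l$, then $\|I[f]\|_p\le C\sqrt{l|I|}$ directly. Otherwise we combine \eqref{eq:fresh}, \eqref{eq:rec} and (a). In this way we obtain
\[
{\mathcal N}_m\le C_m\lambda^\varepsilon l_*+C_m\Lambda\lambda^{-c}{\mathcal N}_{m+4}.
\]
Since $\Lambda=\lambda^{o(1)}$, a bounded number of iterations gives ${\mathcal N}_m\le C_m\lambda^\varepsilon l_*$. This is \eqref{eq:m1}. Inserting it in \eqref{eq:rec} gives \eqref{eq:m2}.
\end{proof}

\begin{prop}\label{prop:E}
Under Assumption~{\rm\ref{ass:1}} there is $c>0$ such that, for each $m$, the following hold simultaneously in $t,t',l,I$ and $j$:
\begin{align}
&|Y_t-Y_{t'}|\prec l^{1-c}\qquad(|t-t'|\le l,\ 1\le l\le\overline T),\tag{E1}\label{E1}\\
&|I[\nabla^mu_j]|\prec\alpha_jl_j^{-m}\sqrt{l_j|I|},\tag{E2}\label{E2}\\
&|I[u_j]-I[u_j(\cdot+4L_je_1)]|\prec\alpha_jl_j+\alpha_jl_j^{\frac12-c}\sqrt{|I|}.\tag{E3}\label{E3}
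\end{align}
\end{prop}

\begin{proof}
We have $\sqrt\kappa+\sum_j\alpha_j\prec\lambda^{-c_0}$. By \eqref{eq:sup}, $|Y_t-Y_{t'}|\prec\lambda^{-c_0}l$ whenever $|t-t'|\le l$ and $l\ge1$. This gives \eqref{E1}, and also (b) of Lemma~\ref{lem:mono} with $l_*=1$. Condition (a) holds, and (c) is void because $u^<=0$. Now \eqref{E2} and \eqref{E3} follow from \eqref{eq:m1} and \eqref{eq:m2}.
\end{proof}

\subsection{Estimates of the separation}\label{sec:sep}

In this subsection and in Proposition~\ref{prop:conv} we use only \eqref{eq:stand} and \eqref{E1}--\eqref{E3}. We take the same $c\le\xi/2$ in all of them. By \eqref{E1}, for every $\nu>0$, w.o.p.
\begin{equation}\label{eq:ball}
|Y_t-Y_{t'}|\le\tfrac12\max\{\lambda^\nu,|t-t'|\}\quad\mbox{for all }t,t' .
\end{equation}
Consequently,
\begin{equation}\label{eq:time}
|t-t'|\prec1+|(X_t-X_{t'})\cdot e_1| .
\end{equation}

We now use the level $s$ as the time parameter. Let $V(s):=\Pi X_{\sigma(s)}$, with $V(s):=0$ if $\sigma(s)=\infty$. Let ${\mathcal F}_s$ be the usual augmentation of the filtration generated by $B^1$, $B^2$ and each $W_j$ on $\{x_1\le s+4L_j\}$. Then $V(s)$ is ${\mathcal F}_{s-1}$-measurable. Put $\overline\Gamma_j(y):=\int_\R\Gamma_j(a,y)da$ and
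\[
M_j(s):=\int_{(0,s]\times\R^n}\overline\Gamma_j(V(a)-y)\,W_j(4L_j+da,dy).
\]
This is a continuous $({\mathcal F}_s)$-martingale. By \eqref{eq:ker}, its bracket grows at rate at most $C\alpha_j^2l_j$.

\begin{lem}\label{lem:layer}
Simultaneously for all $j$ and $s<s'$,
\[
\Big|\int_{\sigma(s)}^{\sigma(s')}u_j(X_t)dt-M_j(s')+M_j(s)\Big|\prec\alpha_jl_j+\alpha_jl_j^{\frac12-c}\sqrt{s'-s}.
\]
\end{lem}

\begin{proof}
We drop the index $j$ from $\alpha_j$, $l_j$ and $L_j$. By \eqref{E2} and \eqref{eq:time}, both the integral and the martingale increment are $\prec\alpha\sqrt{l(1+s'-s)}$. For $l\le\lambda^\nu$ this proves the assertion up to a factor $\lambda^\nu$. Since $\nu$ is arbitrary, we may assume $l>\lambda^\nu$. The same bound allows us to assume that $s$ and $s'$ are multiples of $L$. By \eqref{E3} we may replace $u_j$ with $u_j(\cdot+4Le_1)$.

Let $I_k$ and ${\mathcal G}_s$ be as in the proof of Lemma~\ref{lem:mono}. By \eqref{eq:ball}, w.o.p.\ the integral is the sum over $s\le kL<s'$ of
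\[
\int_{I_k}u_j(X_t+4Le_1)dt=\int H_k(a,y)\,W_j(4L+da,dy),
\]
where $H_k(a,y):=\int_{I_k}\Gamma_j(X_t-(a,y))dt$. The kernel $H_k$ is ${\mathcal G}_{(k+2)L}$-measurable and vanishes unless $4L+a\ge(k+2)L$. So it is independent of the noise against which it is integrated, which justifies the identity.

The quantity to be estimated is therefore, w.o.p., an It\^o integral for the filtration $({\mathcal G}_{4L+a})_a$, with integrand
\[
H(a,y):=\sum_kH_k(a,y)-\overline\Gamma_j(V(a)-y){\bf 1}_{(s,s']}(a).
\]
Let $s+4L\le a\le s'-4L$. By \eqref{eq:ball}, only the times with $|t-\sigma(a)|\le2L$ contribute to $\sum_kH_k(a,y)$, and all of them lie in $[\sigma(s),\sigma(s')]$. For these times, \eqref{E1} gives
\[
|X_t-(a+t-\sigma(a),V(a))|\prec l^{1-c}.
\]
Hence \eqref{eq:ker} yields $|H(a,y)|\prec\alpha l^{1-\frac d2-c}$. If $a$ is within distance $4L$ of $s$ or $s'$, we use $|H(a,y)|\prec\alpha l^{1-\frac d2}$. For all other $a$ we have $H(a,\cdot)=0$. In each case the support of $H(a,\cdot)$ has volume $\prec l^{d-1}$. Thus
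\[
\int|H(a,y)|^2da\,dy\prec\alpha^2l^2+\alpha^2l^{1-2c}(s'-s),
\]
and the assertion follows.
\end{proof}

We restore the particle indices and define
\[
Z(s):=Y^2_{\sigma^2(s)}-Y^1_{\sigma^1(s)},\qquad M:=\sum_j(M_j^2-M_j^1).
\]
Thus $\Pi Z(s)=V^2(s)-V^1(s)$ is the separation in the cross-section at level $s$, and the first coordinate of $Z(s)$ is the difference of the arrival times. We have $d\langle M\rangle_s=D_\lambda(\Pi Z(s))ds$, where
\[
D_\lambda:=\sum_jD_{\lambda,j},\qquad D_{\lambda,j}(z):=\int_{\R^n}\big(\overline\Gamma_j(y+z)-\overline\Gamma_j(y)\big)^2dy .
\]
By \eqref{eq:ker},
\begin{equation}\label{eq:D1}
|D_{\lambda,j}(z)|\le C\alpha_j^2l_j\min\{1,|z|^2/l_j^2\},\qquad|D_\lambda(z)|\le C\theta^2|z|^\xi .
\end{equation}
Without the cutoff $\vartheta$, Plancherel's formula expresses $\theta^{-2}D_\lambda$ as the integral defining $D$ with the additional factor $\rho^2\sum_{j\le J}\psi_j^2$. The cutoff changes each $D_{\lambda,j}$ by at most $C\Lambda^{-1}$ times its bound in \eqref{eq:D1}. Hence, for fixed $\nu,K>0$, dominated convergence gives
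\begin{equation}\label{eq:D2}
\sup_{\lambda^\nu\le|z|\le K\lambda}|z|^{-\xi}\,|\theta^{-2}D_\lambda(z)-D(z)|\to0 .
\end{equation}

\begin{prop}\label{prop:loc}
Let $\nu,K>0$. There is $\delta\in(0,\nu]$ such that the following holds w.o.p. For all integers $s_0\in[0,KT]$ and $r\in[\lambda^\nu,K\lambda]$ with $|\Pi Z(s_0)|\le r$,
\[
\sup_{s_0\le s\le s_0+\tau(r)}|Z(s)-Z(s_0)-M(s)+M(s_0)|\le\lambda^{-\delta}r .
\]
\end{prop}

\begin{proof}
Fix $s_0$ and $r$, write $\tau=\tau(r)$, and work on the event $|\Pi Z(s_0)|\le r$. For $0\le t\le2\tau$ put
\[
\tilde X^i_t:=X^i_{\sigma^i(s_0)+t},\quad U_t:=\tilde X^2_t-\tilde X^1_t,\quad
A_j(t):=\int_0^t\big(u_j(\tilde X^2_{t'})-u_j(\tilde X^1_{t'})\big)dt' .
\]
We first show that
\begin{equation}\label{eq:apr}
\sup_{t\le2\tau}|U_t|\prec r .
\end{equation}
On an interval $[0,t_1]$ with $t_1\le2\tau$ we use the seminorm
\[
[\phi]:=\sup_{t,t'}|\phi_t-\phi_{t'}|\Big(\frac{\tau}{\max\{|t-t'|,1\}}\Big)^{1/2},
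\]
and we put $S:=\sup|U|+[U]$. The process $U-U_0$ is the sum of the $A_j$ and a Brownian term. The seminorm of the latter is $\prec\sqrt{\kappa\tau}\le Cr^{1-\xi/2}$. By \eqref{E2},
\begin{equation}\label{eq:A1}
[A_j]\prec\alpha_j\sqrt{l_j\tau}=r(l_j/r)^{\xi/2}.
\end{equation}

Suppose that $S\le\lambda^{-\varepsilon_1}l_j$ for some fixed $\varepsilon_1>0$. Expand $u_j(\tilde X^1+U)-u_j(\tilde X^1)$ in powers of $U$ up to degree $m$. Apply Proposition~\ref{prop:young}, with \eqref{E2} and \eqref{eq:sup}, to the term of degree $k\ge1$. Its integral has seminorm $\prec\alpha_j\sqrt{l_j\tau}(S/l_j)^k$. The remainder contributes $\prec\alpha_j\tau(S/l_j)^{m+1}$, which is smaller once $m$ is large in terms of $\varepsilon_1$. Hence
\begin{equation}\label{eq:A2}
[A_j]\prec S(r/l_j)^{\gamma/2}.
\end{equation}
These are pathwise consequences of \eqref{E2} and \eqref{eq:sup}, so they hold simultaneously for all $t_1$.

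Fix $\mu\in(\xi/2,1)$ and $\varepsilon>0$. As long as $S\le r\lambda^{\mu\varepsilon}$, we may use \eqref{eq:A1} for $l_j\le r\lambda^\varepsilon$ and \eqref{eq:A2} for $l_j>r\lambda^\varepsilon$. This gives
\[
S\prec r\lambda^{\varepsilon\xi/2}+S\lambda^{-\varepsilon\gamma/2},
\]
and so $S\le\frac12r\lambda^{\mu\varepsilon}$ w.o.p. Now $S$ is continuous in $t_1$ and is at most $r$ for $t_1=0$. Therefore $S\prec r$ for $t_1=2\tau$, which proves \eqref{eq:apr}.

Let $Q:=\lambda^{c\nu/2}$ and $s_0\le s\le s_0+\tau$. The times $t^i:=\sigma^i(s)-\sigma^i(s_0)$ are at most $2\tau$ by \eqref{eq:ball}. By \eqref{eq:apr} and \eqref{eq:time}, $|t^2-t^1|\prec r$, and hence $|\Pi Z(s)|\prec r$.

Consider the layers with $l_j>Qr$. Layer $j$ contributes $A_j(t^1)$ to $Z(s)-Z(s_0)$, up to an error $\prec r\alpha_j$. By \eqref{eq:A2} and \eqref{eq:stand}, these contributions sum to $\prec rQ^{-\gamma/2}+r^{1-c}$. By \eqref{eq:D1}, the corresponding part of $M$ has bracket
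\[
\prec\tau\sum_{l_j>Qr}\alpha_j^2r^2/l_j\le Cr^2Q^{-\gamma}
\]
over $[s_0,s_0+\tau]$, so its increments there are $\prec rQ^{-\gamma/2}$.

For the layers with $l_j\le Qr$ we apply Lemma~\ref{lem:layer} to each particle. The total error is
\[
\prec\sum_{l_j\le Qr}\big(l_j^{1-c}+r(l_j/r)^{\xi/2}l_j^{-c}\big)\prec Qr^{1-c}.
\]
The Brownian terms are $\prec r^{1-\xi/2}\le r^{1-c}$. Since $Qr^{-c}\le Q^{-1}$, the assertion follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:1}}

The following criterion serves for both main theorems.

\begin{prop}\label{prop:conv}
Assume \eqref{eq:stand} and \eqref{E1}--\eqref{E3}. Suppose that there are $\nu>0$ and an integer-valued $({\mathcal F}_s)$-stopping time $s_*$, bounded by a nonrandom quantity $o(T)$, such that
\[
P(|\Pi Z(s_*)|\ge\lambda^\nu)\to1 .
\]
Then the conclusions of Theorem~{\rm\ref{thm:1}} hold.
\end{prop}

\begin{proof}
Fix $K\ge2$ and put $\cZ^\lambda_t:=\lambda^{-1}(Z(0)+M(Tt))$. Apply Proposition~\ref{prop:loc} with $s_0=0$ and with $r$ a large multiple of $\lambda$. We obtain, w.o.p.,
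\begin{equation}\label{eq:glob}
\sup_{t\le K+1}|\lambda^{-1}Z(Tt)-\cZ^\lambda_t|\le C\lambda^{-\delta}.
\end{equation}
Moreover,
\[
d\langle\cZ^\lambda\rangle_t=\theta^{-2}\lambda^{-\xi}D_\lambda(\Pi Z(Tt))\,dt .
\]
By \eqref{eq:D1}, this density is always bounded by a power of $\lambda$, and on the event \eqref{eq:glob} it is at most $C(1+|\cZ^\lambda_t|^2)$. The Burkholder--Davis--Gundy and Gronwall inequalities give, for every $p$,
\[
\Big\|\sup_{t\le K+1}|\cZ^\lambda_t|\Big\|_p\le C_p,\qquad\|\cZ^\lambda_t-\cZ^\lambda_{t'}\|_p\le C_p\sqrt{|t-t'|}.
\]
So $\cZ^\lambda$ is tight. By \eqref{eq:D1} and \eqref{eq:D2}, $\theta^{-2}\lambda^{-\xi}D_\lambda(\lambda\,\cdot)\to D$ locally uniformly. Hence every limit point $\cZ$ is a continuous martingale from $(0,z_0)$ with bracket $\int D(\Pi\cZ)dt$.

We next show that $\Pi\cZ$ leaves $0$ immediately. Fix $\varepsilon,t\in(0,1)$. We claim that
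\begin{equation}\label{eq:leave}
\limsup_{\lambda\to\infty}P\Big(\sup_{s\le2tT}|\Pi Z(s)|<\frac{\varepsilon\lambda}{2}\Big)\le\frac{C\varepsilon^\gamma}{t}.
\end{equation}
It suffices to work on the ${\mathcal F}_{s_*}$-measurable event that $r_0:=|\Pi Z(s_*)|$ lies in $[\lambda^\nu,\varepsilon\lambda]$. Put
\[
N(s):=\Pi\big(Z(s_*)+M(s_*+s)-M(s_*)\big),\qquad r(s):=\max\{r_0,\tau^{-1}(s)\}.
\]
Let $\zeta$ be the infimum of those $s$ for which one of the following holds:
\begin{enumerate}
\item[(1)] $|N(s)|\ge\varepsilon\lambda$;
\item[(2)] $s\ge tT$;
\item[(3)] $|N(s)|\le\lambda^{-\delta/2}r(s)$;
\item[(4)] $|\Pi Z(s_*+s)-N(s)|>2\lambda^{-\delta}r(s)$.
\end{enumerate}
By Proposition~\ref{prop:loc}, w.o.p.\ (4) does not occur for $s\le T$. Before $\zeta$ we have $|N|\ge\lambda^{\nu/2}$ and $|\Pi Z(s_*+\cdot)-N|\le2\lambda^{-\delta/2}|N|$. By \eqref{eq:D2}, the density of $\langle N\rangle$ is then the transverse block of $\theta^2D(N)$, up to an error $o(\theta^2|N|^\xi)$.

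Use \eqref{eq:rad} with $p=\gamma$ and with $p=-\xi/2$. For large $\lambda$ and up to time $\zeta$,
\[
|N(s)|^\gamma-\tfrac{b\gamma n}{4}\theta^2s\ \mbox{ is a submartingale},\qquad
|N(s)|^{-\xi/2}\ \mbox{ is a supermartingale}.
\]
For $R\ge r_0$ let $\zeta_R$ be the first time at which $|N|=R$. The submartingale gives
\[
E[\min\{\zeta_R,\zeta\}\mid{\mathcal F}_{s_*}]\le C\tau(R).
\]
Taking $R=\varepsilon\lambda$, we see that stopping by (2) has probability at most $C\varepsilon^\gamma/t$.

If the process stops by (3), then $\zeta_R\le\zeta<\zeta_{2R}$ for one of the $O(\log\lambda)$ values $R=2^kr_0\le\lambda$. There are two possibilities. Either $\min\{\zeta_{2R},\zeta\}\ge\tau(\lambda^{\delta/4}R)$, which has probability at most $C\lambda^{-\delta\gamma/4}$. Or $r(\zeta)\le\lambda^{\delta/4}R$, so that $|N|$ falls from $R$ to $\lambda^{-\delta/4}R$. By the supermartingale, this has probability at most $\lambda^{-\delta\xi/8}$. Thus stopping by (3) has probability $o(1)$, and \eqref{eq:leave} follows.

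Letting $\varepsilon\to0$ in \eqref{eq:leave}, we find that $\Pi\cZ$ does not vanish identically on any interval $[0,2t]$. By Proposition~\ref{prop:Z}, $\cZ$ is the Richardson diffusion from $z_0$.

It remains to return to physical time. Let $t\le KT$ and $s:=\max\{X^1_t\cdot e_1,0\}$. By \eqref{E1}, $|s-t|\prec T^{1-c}$. By \eqref{eq:apr} with $s_0=0$, we have $|X^2_t-X^1_t|\prec\lambda$. So \eqref{eq:time} gives $|\sigma^i(s)-t|\prec\lambda$ for $i=1,2$. Since $X^2_t-X^1_t=Y^2_t-Y^1_t$, \eqref{E1} yields
\[
|X^2_t-X^1_t-Z(s)|\prec\lambda^{1-c},
\]
simultaneously in $t$. Together with \eqref{eq:glob} and the tightness of $\cZ^\lambda$, this proves the convergence in law. It also shows that $\lambda^{-1}|X^2_t-X^1_t|\le1+\sup_{t'\le K+1}|\cZ^\lambda_{t'}|$ w.o.p. The exceptional event contributes nothing to the moments in the limit, because they are polynomially bounded. Hence the moments converge as well.
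\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:1}}]
By Proposition~\ref{prop:E}, we can apply Proposition~\ref{prop:conv} with $s_*=0$ and $\nu=c_0$. The last formula of the theorem follows from the self-similarity of $\cZ$.
\end{proof}

\section{Case of a fixed flow}\label{sec:fixed}

In this section the flow does not depend on $\lambda$, and its fluctuations may be much larger than its mean.

\begin{ass}\label{ass:2}
We have $-\frac12<h<0$ and $J=\infty$. The constants $\theta>0$, $\kappa>0$ and the point $y_0\in\R^n$ are fixed. The choice $y_0=0$ is allowed.
\end{ass}

These conditions imply \eqref{eq:stand} with $z_0=0$.

\begin{thm}\label{thm:2}
Let $d\ge3$ and let Assumption~{\rm\ref{ass:2}} hold. As $T\to\infty$, the process $(\theta^2T)^{-1/(1-2h)}(X^2_{Tt}-X^1_{Tt})$ converges in law in $C([0,\infty);\R^d)$ to the Richardson diffusion $\cZ$ from $0$. All moments converge for each fixed $t$. In particular,
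\[
E\big[|X^2_t-X^1_t|^2\big]\sim E\big[|\cZ_1|^2\big]\,(\theta^2t)^{\frac2{1-2h}}\qquad(t\to\infty).
\]
\end{thm}

After rescaling, the molecular diffusivity is $\kappa T/\lambda^2$, which tends to $0$. A passive scalar nevertheless loses a positive fraction of its energy.

\begin{cor}\label{cor:diss}
Under the assumptions of Theorem~{\rm\ref{thm:2}}, let $f\in C_c(\R^d)$ be nonzero, and let $\Theta$ be the bounded solution of
\[
\partial_t\Theta+(e_1+u)\cdot\nabla\Theta=\kappa\Delta\Theta,\qquad\Theta(0,x)=f(x/\lambda).
\]
Then for every $t>0$,
\[
\lim_{\lambda\to\infty}\lambda^{-d}E\int\Theta(Tt,x)^2dx=E\int f(x)f(x+\cZ_t)dx<\int f(x)^2dx .
\]
The limit does not depend on $\kappa$.
\end{cor}

\subsection{Estimates of integrals along one trajectory}

The smallest layers are no longer weak. We control them by the forward-backward martingale argument of Lyons and Zheng \cite{LZ88} (see also \cite{KLO12}).

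\begin{lem}\label{lem:LZ}
Let $F$ be a smooth vector field, jointly stationary with $u$ and independent of $B$. For $p\ge2$ and a nonrandom interval $I$,
\[
\|I[\dv F]\|_p\le C_p\,\kappa^{-1/2}\sqrt{|I|}\,\|F(0)\|_p .
\]
\end{lem}

\begin{proof}
Let $I=[t,t']$. The backward and forward It\^o integrals of $F(X)$ against $B$ over $I$ differ by the covariation $\sqrt{2\kappa}\,I[\dv F]$. By Proposition~\ref{prop:stat} and the Burkholder--Davis--Gundy inequality, the forward integral has norm at most $C_p\sqrt{|I|}\|F(0)\|_p$.

The environment seen from $X_{t'}$ is independent of $\hat B_s:=B_{t'-s}-B_{t'}$. Solving the equation backward, we see that $F(X_{t'-s})$ is determined by this environment and by $\hat B$ on $[0,s]$. So the backward integral is, up to sign, an ordinary It\^o integral against $\hat B$. It satisfies the same bound.
\end{proof}

\begin{prop}\label{prop:E2}
Under Assumption~{\rm\ref{ass:2}}, the estimates \eqref{E1}--\eqref{E3} hold with $c=|h|/2$.
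\end{prop}

\begin{proof}
By \eqref{eq:sup} it suffices to consider intervals with integer endpoints. Apply Lemma~\ref{lem:LZ} and \eqref{eq:stream} to the layers with $l_j\le\sqrt{|I|}$, and Proposition~\ref{prop:stat} to the others. This gives
\[
\|I[u]\|_p\le C_p\sqrt{|I|}\sum_{l_j\le\sqrt{|I|}}\alpha_jl_j+C_p|I|\sum_{l_j>\sqrt{|I|}}\alpha_j\le C_p|I|^{1+\frac h2},
\]
and \eqref{E1} follows.

Fix $\nu\in(0,1)$ and let $l_*:=\lambda^\nu$. We check the hypotheses of Lemma~\ref{lem:mono}. Condition (a) holds because $h<0$, and (b) follows from \eqref{E1}. For (c), let $K^<:=\sum_{l_j<l_*}K_j$. By antisymmetry,
\[
u^<\cdot\nabla f=\dv(K^<\nabla f),\qquad\|K^<(0)\nabla f(0)\|_p\le C_p\,l_*/l(f).
\]
So (c) follows from Lemma~\ref{lem:LZ}.

We have $\sum_i\alpha_i\sqrt{\min\{l_i,l\}}\le Cl^{\frac12+h}$. Hence Lemma~\ref{lem:mono} gives \eqref{E2} and \eqref{E3} for $l_j\ge l_*$, with an additional factor $\lambda^\nu$. For $l_j<l_*$, Lemma~\ref{lem:LZ} and \eqref{eq:stream} give $|I[\nabla^mu_j]|\prec\alpha_jl_j^{1-m}\sqrt{|I|}$, and the same for a shift of $u_j$. This again yields \eqref{E2} and \eqref{E3} up to the factor $\lambda^\nu$. Since $\nu$ is arbitrary, the proof is complete.
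\end{proof}

\subsection{Proof of Theorem~\ref{thm:2}}

We use Nash's estimate \cite{Na58}: a diffusion with generator $\kappa\Delta+w\cdot\nabla$, where $w$ is smooth and divergence-free, has transition density at most $C_d(\kappa t)^{-d/2}$. No bound on $w$ is needed. Indeed, for the process killed outside a ball, the drift drops out of the energy identities of the equation and of its adjoint, and one then lets the ball increase.

\begin{proof}[Proof of Theorem~{\rm\ref{thm:2}}]
By Propositions~\ref{prop:E2} and \ref{prop:conv}, we only have to find the stopping time $s_*$. Let $t_0:=\sqrt T$ and $\nu:=1/(5n)$. Let $s_*$ be the first integer $s\in[0,2t_0]$ with $|\Pi Z(s)|\ge\lambda^\nu$, and put $s_*:=\lfloor2t_0\rfloor$ if there is none. Consider the tube around the first trajectory,
\[
{\mathcal T}:=\big\{x:\ 0\le x_1\le2t_0,\ |\Pi x-V^1(\lfloor x_1\rfloor)|\le2\lambda^\nu\big\}.
\]
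It is determined by $u$ and $B^1$, and its volume is at most $Ct_0\lambda^{1/5}$. Since $d\ge3$ and $T\ge c\lambda$, Nash's estimate gives
\[
P(X^2_{t_0}\in{\mathcal T})\le Ct_0^{1-\frac d2}\lambda^{\frac15}\le C\lambda^{\frac15-\frac14}\to0 .
\]
By \eqref{eq:ball}, w.o.p.\ $X^2_{t_0}\cdot e_1\in[0,2t_0]$. For $s:=\lfloor X^2_{t_0}\cdot e_1\rfloor$, \eqref{eq:time} and \eqref{E1} give $|\Pi X^2_{t_0}-V^2(s)|\prec1$. Hence, with probability tending to $1$, $|V^2(s)-V^1(s)|\ge\lambda^\nu$. On this event $|\Pi Z(s_*)|\ge\lambda^\nu$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{cor:diss}}]
Given $u$, the value $\Theta(Tt,x)^2$ is the mean of $f(\hat X^1_{Tt}/\lambda)f(\hat X^2_{Tt}/\lambda)$. Here $\hat X^1$ and $\hat X^2$ start from $x$, have drift $-e_1-u$ and have independent noises. By stationarity and the reflection $x\mapsto-x$, their difference has the law of $X^1-X^2$ with $y_0=0$. Integrating over $x$ and using stationarity again, we get
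\[
\lambda^{-d}E\int\Theta(Tt,x)^2dx=E\int f(x)f\big(x+\lambda^{-1}(X^2_{Tt}-X^1_{Tt})\big)dx .
\]
Theorem~\ref{thm:2} gives the limit. The inequality is strict because $\cZ_t\ne0$ almost surely.
\end{proof}

\appendix
\section{Appendix}

The following is the borderline case of Young's estimate for integrals of H\"older functions.

\begin{prop}\label{prop:young}
Let $\tau\ge1$, and let $f$ and $\phi$ be continuous functions on an interval of length at most $2\tau$. Suppose that $|f|\le F$ and $|\phi|\le\Phi$. Suppose also that for every subinterval $I=[t,t']$, with $|I|_*:=\max\{|I|,1\}$,
\[
\Big|\int_If\Big|\le F\sqrt{|I|_*},\qquad|\phi_{t'}-\phi_t|\le\Phi\sqrt{|I|_*/\tau}.
\]
Then $|\int_If\phi|\le CF\Phi\log(2+\tau)\sqrt{|I|_*}$ for every $I$, where $C$ is universal.
\end{prop}

\begin{proof}
We may assume $|I|>1$. Divide $I$ into $2^k$ equal parts. Let $S_k$ be the integral of $f\phi$ with $\phi$ frozen at the left endpoint of each part. Then $|S_0|\le F\Phi\sqrt{|I|}$. As long as $2^{-k}|I|\ge1$,
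\[
|S_{k+1}-S_k|\le2^k\cdot F\Phi\,\frac{2^{-k}|I|}{\sqrt\tau}\le\sqrt2\,F\Phi\sqrt{|I|}.
\]
For the first $k$ with $2^{-k}|I|<1$, we have $|S_k-\int_If\phi|\le F\Phi|I|/\sqrt\tau\le\sqrt2F\Phi\sqrt{|I|}$. Summing these bounds proves the assertion.
\end{proof}

\end{document}
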